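# Counterexamples to Monod's isomorphism conjecture in bounded cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monod's conjecture predicts that the continuous bounded cohomology of a connected semisimple Lie group with finite centre is isomorphic, through the comparison map, to its continuous cohomology. We disprove it. The comparison map has a nonzero kernel in degree 5 for $\mathrm{SL}_3(\mathbb C)$ and in degree 7 for $\mathrm{SL}_4(\mathbb R)$. It has a nonzero kernel for every simple Lie group of higher rank outside a short list.

## 1. Introduction

Coefficients are trivial and real unless stated otherwise. The continuous cohomology $H_c^*(G)$ is computed by the continuous $G$-invariant functions on $G^{r+1}$, with the homogeneous coboundary $\delta$. The bounded functions compute $H^*_{cb}(G)$, and their inclusion induces the *comparison map* $H^*_{cb}(G)\to H^*_c(G)$.

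**Conjecture** (Monod [Mo3, Problem A]; see [HO1]). *If $G$ is a connected semisimple Lie group with finite centre and no compact factors, the comparison map is an isomorphism.*

### Previous results

Surjectivity goes back to a question of Dupont [Du]. Hartnick and Ott [HO1], using a theorem of Gromov, showed that the image contains all characteristic classes. Kupers, Rudenko and Sierra [KRS] have announced a proof of surjectivity in general.

Injectivity is known in the following degrees.

- Degree 2, for all $G$ (Burger–Monod [BM]).
- Degree 3, for several families, including $\mathrm{SL}_n(\mathbb R)$ [Mo2], the classical complex groups [BBI, DM], $\mathrm{SO}_0(n,1)$ [Pi] and $\mathrm{SU}(n,1)$ [BS].
- Degree 4, for $\mathrm{SL}_2(\mathbb R)$ [HO2], $\mathrm{SO}_0(n,1)$ [BS], and the complex symplectic and odd orthogonal groups (Gu–Cheng–Qi [GCQ], using work of Blatz).

To my knowledge, no counterexample was known, and injectivity was undecided for every noncompact simple group in every degree at least 5.

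### New results

**Theorem 1.** *Let $G$ be a connected simple Lie group with finite centre and real rank at least 2. Suppose that its Lie algebra is not $\mathfrak{sl}_3(\mathbb R)$, $\mathfrak{so}_5(\mathbb C)$, $\mathfrak{so}(2,q)$ with $q$ odd, or of type $G_2$ or $F_4$. Then the comparison map is not injective. In particular, its kernel is nonzero*

- *for $\mathrm{SL}_n(\mathbb C)$, $n\ge3$, in each degree $5,7,\dots,2n-1$;*
- *for $\mathrm{SL}_n(\mathbb R)$, $n\ge4$, in each degree $4j+3$ with $7\le 4j+3\le 2n-1$;*
- *for $\mathrm{SU}(p,q)$, $p\ge q\ge2$, in each degree $5,7,\dots,2q+1$.*

We do not decide the excluded groups or the groups of rank one.

Restriction to a lattice is injective in bounded cohomology [Mo1, §8.6]. Hence $H_b^*(\Lambda)\to H^*(\Lambda)$ has a nonzero kernel in the same degrees for every lattice $\Lambda<G$. For example, this holds in degree 7 for $\mathrm{SL}_n(\mathbb Z)$, $n\ge4$.

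Theorem 1 follows from a general criterion. A finite-dimensional complex representation $W$ of a Lie group $S$ has Borel classes $\beta_{2k-1}(W)\in H_c^{2k-1}(S)$, defined in §2.

**Theorem 2.** *Let $G$ be as in the conjecture and let $\rho:G\to \mathrm{GL}(W)$ be a finite-dimensional complex representation. Let $S<G$ be a connected semisimple subgroup with finite centre, and let $X\in\mathfrak g$ centralize $S$. Suppose that $W=\bigoplus_{x\in\mathbb R}W_x$, where $X$ acts on $W_x$ by the scalar $x$. If $k\ge2$ and*
$$\sum_x x\,\beta_{2k-1}(W_x)\ne0\quad\text{in }H_c^{2k-1}(S),\tag{1}$$
*then the comparison map of $G$ is not injective in degree $2k+1$.*

### Method and credit

Our method resembles that of Kim, Kim and Kuessner [KKK]. They integrate the Borel form over simplices that run to infinity, obtain convergence from exponential decay, and apply Stokes' theorem on an exhaustion. They then detect the result on the image of a fundamental class.

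We prove a decay estimate that is uniform over all simplices, and apply it to a nonlinear modification of the Borel form. This gives an invariant $2k$-cochain $Q$ with $\delta Q$ bounded. We then show that $Q$ is unbounded on a family of cycles of bounded $\ell^1$-norm. For $\mathrm{SL}_3(\mathbb C)$, these are images of the fundamental class of $M\times S^1$, where $M$ is a closed hyperbolic 3-manifold.

Affine simplices of positive matrices were used for Borel forms by Hamida [Ha] and Brown [Br]. The link between injectivity and $\ell^1$-norms of chains is due to Matsumoto and Morita [MM]. The degree-five case is foreshadowed by Goncharov's observation [Go] that $D(z)\log|z|$, with $D$ the Bloch–Wigner dilogarithm, satisfies the functional equation of the trilogarithm. We do not use that observation in the proofs.

We need surjectivity of the comparison map at one point. Our estimate gives it quickly, so we include a proof in §5, without claiming priority.

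## 2. A uniform decay estimate

Fix $k\ge2$ and put $m=2k-1$. Let $P_n$ be the cone of positive definite Hermitian $n\times n$ matrices. The group $\mathrm{GL}_n(\mathbb C)$ acts on it by $H\mapsto gHg^*$. The *Borel form* is
$$\omega=(\sqrt{-1})^{k-1}\operatorname{tr}\big((H^{-1}dH)^m\big).$$
It is real, invariant, and additive under block sums. Positive even powers of a matrix-valued 1-form have trace zero. It follows that $\omega$ is closed, and that it is unchanged when $H$ is multiplied by a positive function.

Write $[H_0,\dots,H_m]$ for the affine simplex in $P_n$ with these vertices. Then
$$B(H_0,\dots,H_m)=\int_{[H_0,\dots,H_m]}\omega$$
is a continuous invariant cocycle. For a representation $\rho$ on $W=\mathbb C^n$, substituting $H_i=\rho(g_i)\rho(g_i)^*$ defines the Borel class $\beta_m(W)$.

### Logarithmic coordinates

Let $r\ge1$. Let $H=(H_0,\dots,H_r)$ be a tuple of positive semidefinite matrices whose sum is positive definite. We call the tuple *positive* if every $H_i$ is positive definite. For $s\in\mathbb R^{r+1}$ put
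$$H(s)=\sum_i e^{s_i}H_i .$$
Let $\Omega_H$ be the pullback of $\omega$ under $s\mapsto H(s)$, and put $\tau_H=\frac1n\,d\log\det H(s)$. Both forms are closed. We regard forms on a vector space as functions with values in its exterior algebra of covectors.

Let $\mathbf 1=(1,\dots,1)$ and $V_r=\mathbb R^{r+1}/\mathbb R\mathbf 1$. The form $\Omega_H$ descends to $V_r$. The form $\tau_H$ is invariant under translation along $\mathbf 1$, and $\tau_H(\mathbf 1)=1$.

Give $V_r$ the volume form $\mathrm{vol}=\iota_{\mathbf 1}(ds_0\wedge\dots\wedge ds_r)$. The coordinates $t_i=e^{s_i}/\sum_je^{s_j}$ identify $V_r$ with the oriented open standard simplex. In particular, $B(H)=\int_{V_m}\Omega_H$.

Let $Z_r$ be the compact convex set of positive semidefinite tuples $A=(A_0,\dots,A_r)$ with $\sum A_i=I$. A tuple $H$ defines a map $V_r\to Z_r$, $s\mapsto A^s$, by
$$A^s_i=H(s)^{-1/2}\,e^{s_i}H_i\,H(s)^{-1/2}.$$
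Since $H(s+u)=H(s)^{1/2}\big(\sum_i e^{u_i}A_i^s\big)H(s)^{1/2}$, invariance gives
$$\Omega_H(s+u)=\Omega_{A^s}(u),\qquad \tau_H(s+u)=\tau_{A^s}(u).\tag{2}$$

Call $A\in Z_r$ *decomposable* if there is a partition $\{0,\dots,r\}=J\sqcup L$ into nonempty sets with $A_jA_l=0$ for all $j\in J$ and $l\in L$.

**Lemma 3.** *Fix a decomposition of $\mathbb C^n$ into one or more coordinate blocks, and let $Z\subset Z_r$ be the set of block-diagonal tuples. Let $F:Z\to\mathbb R$ be Lipschitz and vanish on the decomposable tuples. Then*
$$\sup_H\int_{V_r}|F(A^s)|\,\mathrm{vol}<\infty,$$
*where $H$ ranges over all positive block-diagonal tuples.*

*Proof.* All constants in this proof are independent of $H$. Fix a Euclidean norm on $V_r$ and put
$$q_A(v)=\sum_{i<j}(v_i-v_j)^2\operatorname{tr}(A_iA_j),\qquad \lambda(A)=\min_{v\in V_r,\ |v|=1}q_A(v).$$
We have $\operatorname{tr}(A_iA_j)\ge0$, with equality exactly when $A_iA_j=0$. So the zero set of $\lambda$ in $Z$ is the set $Z^{\rm dec}$ of decomposable tuples.

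The functions $\lambda$ and $\operatorname{dist}(\cdot,Z^{\rm dec})$ are continuous and semialgebraic on the compact semialgebraic set $Z$, and they have the same zeros. By Łojasiewicz's inequality [BCR, Corollary 2.6.7], there is $\gamma>0$ with $\operatorname{dist}(A,Z^{\rm dec})\le C\lambda(A)^\gamma$. It therefore suffices to bound $\int\lambda(A^s)^\gamma\,\mathrm{vol}$.

Write $H_i=M_iM_i^*$. The Cauchy–Binet formula gives
$$\det H(s)=\sum_{\nu\in N}c_\nu e^{\langle\nu,s\rangle},\qquad N=\Big\{\nu\in\mathbb Z_{\ge0}^{r+1}:\sum_i\nu_i=n\Big\}.$$
Here $c_\nu$ is the sum of $|\det|^2$ over all choices of $\nu_i$ columns from each $M_i$. Each $M_i$ is invertible, so some such choice is a basis, and $c_\nu>0$.

Let $p_\nu(s)=c_\nu e^{\langle\nu,s\rangle}/\det H(s)$, a probability distribution on $N$. Computing the Hessian of $\log\det H(s)$ in two ways gives
$$\operatorname{Var}_{p(s)}\langle\nu,v\rangle=\sum_i v_i^2\operatorname{tr}A^s_i-\operatorname{tr}\Big(\big(\sum_i v_iA^s_i\big)^2\Big)=q_{A^s}(v).$$

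Fix $s$. Choose $\nu^0\in N$ of largest probability. For $j=1,\dots,r$, choose $\nu^j$ of largest probability outside the affine span of $\nu^0,\dots,\nu^{j-1}$. Then $p_{\nu^0}\ge\dots\ge p_{\nu^r}$.

Take a unit vector $v\in V_r$ with $\langle\nu^j-\nu^0,v\rangle=0$ for all $j<r$. Every $\nu$ with $\langle\nu-\nu^0,v\rangle\ne0$ has $p_\nu\le p_{\nu^r}$. Hence
$$\lambda(A^s)\le\sum_\nu p_\nu\langle\nu-\nu^0,v\rangle^2\le Cp_{\nu^r}.$$
Put
$$y_j(s)=\log\frac{p_{\nu^j}}{p_{\nu^0}}=\langle\nu^j-\nu^0,s\rangle+\log\frac{c_{\nu^j}}{c_{\nu^0}}.$$
At the chosen $s$ we have $y_j\le0$, so $p_{\nu^r}\le p_{\nu^j}\le e^{-|y_j|}$ for all $j$. Consequently, for every $s$,
$$\lambda(A^s)^\gamma\le C\sum_{(\nu^0,\dots,\nu^r)}\exp\Big(-\gamma\max_{1\le j\le r}|y_j(s)|\Big),$$
where the sum runs over the finitely many affinely independent tuples in $N$.

For each such tuple, $(y_1,\dots,y_r)$ is an affine coordinate system on $V_r$ whose linear part does not depend on $H$. So each summand has a finite integral that does not depend on $H$. ∎

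**Lemma 4.** *Let $r\le m+2$. Let $A\in Z_r$ be decomposable with respect to $J\sqcup L$, where $|J|\le|L|$. Then $\Omega_A$ is pulled back from $\mathbb R^L/\mathbb R\mathbf 1$, a space of dimension at most $r-1$.*

*Proof.* The matrices $\sum_{j\in J}A_j$ and $\sum_{l\in L}A_l$ have sum $I$ and product $0$. They are therefore complementary orthogonal projections. Thus $\sum e^{u_i}A_i$ is a block sum, and $\Omega_A=\Omega'+\Omega''$, with $\Omega'$ pulled back from $\mathbb R^J/\mathbb R\mathbf 1$ and $\Omega''$ from $\mathbb R^L/\mathbb R\mathbf 1$.

Since $m\ge3$, we have $|J|\le(m+3)/2\le m$. So $\Omega'$ is an $m$-form on a space of dimension less than $m$, and it vanishes. ∎

**Corollary 5.** *The cocycle $B$ is bounded.*

*Proof.* Take $r=m$ and write $\Omega_A(0)=F(A)\,\mathrm{vol}$. The function $F$ is polynomial, and it vanishes on decomposable tuples by Lemma 4. Apply (2) and Lemma 3. ∎

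## 3. A cochain with bounded coboundary

Use the standard Euclidean norm on covectors of $\mathbb R^{r+1}$, and let $\iota_i$ be contraction with $\partial/\partial s_i$. For an $m$-covector $\Omega\neq0$ define
$$\Phi(\Omega)=\Big(\sum_i\frac{|\iota_i\Omega|^2}{m|\Omega|^2}\,ds_i\Big)\wedge\Omega,$$
and put $\Phi(0)=0$. The coefficients in the bracket are nonnegative and sum to 1. The map $\Phi$ has four properties.

- **(a)** It is Lipschitz, because it is homogeneous of degree one and smooth away from $0$.
- **(b)** It commutes with permutations of the coordinates and with pullback under coordinate projections.
- **(c)** If $\iota_{\mathbf 1}\Omega=0$, then $\iota_{\mathbf 1}\Phi(\Omega)=\Omega$.
- **(d)** $|\iota_i\Phi(\Omega)|\le2|\iota_i\Omega|$, by the Leibniz rule and $|\iota_i\Omega|\le|\Omega|$.

Applying $\Phi$ pointwise, define
$$\eta_H=\Phi(\Omega_H)-\tau_H\wedge\Omega_H .$$
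This $(m+1)$-form depends continuously on $(H,s)$. By (c), it descends to $V_r$. By (2), $\eta_H(s+u)=\eta_{A^s}(u)$. By (b), if $H_i=0$, then $\eta_H$ is the pullback of $\eta_{\partial_iH}$, where $\partial_iH$ omits the $i$-th entry.

We next estimate $\eta_H$. Formula (2) at $u=0$ reads
$$\Omega_H(s)=(\sqrt{-1})^{k-1}\operatorname{tr}\Big(\big(\sum_i A_i^s\,ds_i\big)^m\Big),\qquad \tau_H(s)=\frac1n\sum_i\operatorname{tr}(A_i^s)\,ds_i.$$
Together with (d), this gives $|\iota_i\eta_H(s)|\le C\|A_i^s\|$. For positive $H$ and every $j$, we also have $\|A_i^s\|\le e^{s_i-s_j}\operatorname{tr}(H_iH_j^{-1})$.

Let $r>m$, and let $J$ be any set of $r-m$ indices. An $(m+1)$-covector on $V_r$ that is killed by all $\iota_i$, $i\in J$, comes from an $m$-dimensional quotient, so it is zero. Thus $\sum_{i\in J}|\iota_i(\cdot)|$ is a norm on these covectors. For positive $H$ we obtain
$$|\eta_H(s)|\le C_H\sum_{i\in J}e^{s_i-\max_js_j},\tag{3}$$
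where $C_H$ is locally bounded in $H$.

Put $\operatorname{osc}(s)=\max_i s_i-\min_i s_i$, which is a norm on $V_r$. For $r=m+1$, estimate (3) gives $|\eta_H(s)|\le C_He^{-\operatorname{osc}(s)}$. Therefore
$$Q_n(H_0,\dots,H_{m+1})=\int_{V_{m+1}}\eta_H$$
converges and is continuous on $P_n^{m+2}$.

The cochain $Q_n$ is $\mathrm{GL}_n(\mathbb C)$-invariant, and it is alternating by (b). Multiplying one $H_i$ by a positive scalar translates $\eta_H$, so it leaves $Q_n$ unchanged. In particular, **$Q_n$ vanishes whenever two of its arguments are proportional.**

**Proposition 6.** *The coboundary $\delta Q_n$ is bounded.*

*Proof.* Put $r=m+2$. Fix a smooth compactly supported probability density $\psi$ on $V_r$. Define the smooth form
$$\tilde\eta_H(s)=\int_{V_r}\psi(u)\,\eta_H(s+u)\,du .$$
By (2),
$$d\tilde\eta_H(s)=E(A^s)\,\mathrm{vol},\qquad\text{where }E(A)=-\int_{V_r}d\psi\wedge\eta_A .$$

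*Step 1: $\int|d\tilde\eta_H|$ is bounded uniformly in positive $H$.* The forms $\Omega_A(u)$ and $\tau_A(u)$ are smooth in $(A,u)$ near the compact set $Z_r\times\operatorname{supp}\psi$. So $E$ is Lipschitz on $Z_r$, by (a).

Suppose that $A$ is decomposable. Take $L$ as in Lemma 4 and choose $l\in L$. Write
$$\eta_A=\big(\Phi(\Omega_A)-ds_l\wedge\Omega_A\big)+(ds_l-\tau_A)\wedge\Omega_A .$$
By Lemma 4, (b) and (c), the first summand is pulled back from $\mathbb R^L/\mathbb R\mathbf 1$. The same is true of its smoothing. That space has dimension at most $m+1$, so the smoothing is closed. The second summand is a smooth closed form on $V_r$, so its smoothing is closed too.

Thus $E(A)=0$ for decomposable $A$, and Lemma 3 gives the uniform bound.

*Step 2: $\int_{V_r}d\tilde\eta_H=\delta Q_n(H)$.* Fix a positive tuple $H$, and let $\bar s$ denote the mean of the coordinates of $s$. The simplices
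$$\Sigma_R=\{s\in V_r: s_i-\bar s\ge-R\text{ for all }i\}$$
exhaust $V_r$ as $R\to\infty$. Their oriented boundaries are $\sum_i(-1)^iF_{i,R}$, where $F_{i,R}$ is the facet $s_i-\bar s=-R$.

Parametrize $F_{i,R}$ by $s'=\pi_i(s)\in V_{r-1}$, where $\pi_i$ forgets $s_i$. This parametrization is affine and orientation-preserving, and its linear part does not depend on $R$. Its domains exhaust $V_{r-1}$.

On $F_{i,R}$, the coordinate $s_i$ is the smallest. Apply (3) at $s+u$, with $J$ consisting of $i$ and the index of a smallest coordinate of $s'$. This gives
$$|\eta_H(s+u)|\le C'_He^{-\operatorname{osc}(s')}\qquad(s\in F_{i,R},\ u\in\operatorname{supp}\psi),$$
with $C_H'$ independent of $R$.

For fixed $s'$ we have $s_i\to-\infty$ as $R\to\infty$. Hence $\eta_H(s+u)$ tends to $\pi_i^*\big(\eta_{\partial_iH}(s'+\pi_iu)\big)$. Dominated convergence, and translation invariance of the integral over $V_{r-1}$, give
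$$\int_{F_{i,R}}\tilde\eta_H\longrightarrow Q_n(\partial_iH).$$
Now apply Stokes' theorem on $\Sigma_R$ and let $R\to\infty$, using the integrability from Step 1. This proves Step 2, and the two steps prove the proposition. ∎

## 4. Block-diagonal tuples

Fix a decomposition $\mathbb C^n=\bigoplus_b\mathbb C^{n_b}$ into coordinate blocks. Write $H^b$ for the $b$-th block of a block-diagonal matrix or tuple. On $\prod_bP_{n_b}$, let $\omega_b$ be the Borel form of the $b$-th factor, and put
$$f_b=\frac1{n_b}\log\det H^b-\frac1n\log\det H,\qquad \xi=\sum_bf_b\,\omega_b .$$
Define $T(H_0,\dots,H_m)=\int_{[H_0,\dots,H_m]}\xi$.

**Proposition 7.** *The function*
$$Q_n(H)-\sum_bQ_{n_b}(H^b)-\delta T(H)$$
*is bounded on positive block-diagonal tuples $H=(H_0,\dots,H_{m+1})$.*

*Proof.* Since $\Omega_H=\sum_b\Omega_{H^b}$, we have
$$\eta_H-\sum_b\eta_{H^b}-\sum_b(\tau_{H^b}-\tau_H)\wedge\Omega_{H^b}=\Phi\Big(\sum_b\Omega_{H^b}\Big)-\sum_b\Phi(\Omega_{H^b}).\tag{4}$$
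The last sum on the left is the pullback of $d\xi$. The form $\xi$ is unchanged when $H$ is multiplied by a positive function. So, by Stokes' theorem on the affine simplex, that sum has integral $\delta T(H)$ over $V_{m+1}$.

By (2) and (a), the right side of (4) equals $F(A^s)\,\mathrm{vol}$ for a Lipschitz function $F$ on the block-diagonal part of $Z_{m+1}$.

If $A$ is decomposable, then all its blocks are decomposable with respect to the same partition. By Lemma 4, (b) and (c), the right side of (4) for $A$ is pulled back from a space of dimension at most $m$. It is an $(m+1)$-form, so $F(A)=0$. Apply Lemma 3. ∎

## 5. Borel classes of representations

Let $G$ be as in the conjecture. Quotients by finite central subgroups change neither $H_c^*$ nor $H_{cb}^*$. In this section and in §7 we may therefore assume that $G$ lies in the simply connected group with Lie algebra $\mathfrak g_{\mathbb C}$. Every finite-dimensional representation of $\mathfrak g$ then integrates to $G$.

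Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition, with involution $\sigma$. Let $U$ be the compact group with Lie algebra $\mathfrak k\oplus\sqrt{-1}\,\mathfrak p$, and let $\pi:U\to U/K$ be the projection. We use complex coefficients in this section. The van Est isomorphism and compact duality give
$$H_c^*(G)\cong(\Lambda^*\mathfrak p^*)^K\cong H^*(U/K).$$

Give a representation $(\rho,W)$ a $U$-invariant inner product. Then $\beta_m(W)$ corresponds to the pullback of $\omega$ under $gK\mapsto\rho(g)\rho(g)^*$. Indeed, the straight-line homotopy in $P_n$ between affine simplices and images of geodesic simplices is equivariant and compatible with faces. Up to a nonzero constant depending only on $m$, this pullback is the form
$$(Y_1,\dots,Y_m)\mapsto\operatorname{Alt}\operatorname{tr}\big(\rho(Y_1)\cdots\rho(Y_m)\big),\qquad Y_i\in\mathfrak p.\tag{5}$$

Let $W^\sigma$ denote $\rho\circ\sigma$. It is isomorphic to the conjugate dual $\overline W^{\,*}$. Since $\sigma=-1$ on $\mathfrak p$ and $m$ is odd,
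$$\beta_m(W^\sigma)=-\beta_m(W).\tag{6}$$

We use four published results.

1. The invariant polynomials of degree $k$ on $\mathfrak g_{\mathbb C}$ are spanned by the polynomials $p_W(Y)=\operatorname{tr}(\rho(Y)^k)$ [Bou, VIII §8.3].
2. Cartan's map $\mathrm{tg}$ sends these polynomials onto the primitive classes in $H^{2k-1}(U)$. Its kernel consists of the polynomials in invariants of lower degree. It sends $p_W$ to a fixed nonzero multiple of $x_W=[\operatorname{tr}((\rho^{-1}d\rho)^{2k-1})]$ [Ca; GHV, Ch. VI].
3. The image of $\pi^*:H^*(U/K)\to H^*(U)$ is generated by primitive classes. Its kernel is the ideal generated by the positive-degree characteristic classes of the $K$-bundle $\pi$ [Ca, §10; GHV, Ch. X].
4. These characteristic classes, viewed in $H^*_c(G)$, have bounded representatives [HO1, Theorem 2 and §2].

**Proposition 8.**

*(i) If $p_W-p_{W^\sigma}$ is not a polynomial in invariants of lower degree, then $\beta_{2k-1}(W)\ne0$.*

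*(ii) The comparison map of $G$ is surjective.*

*Proof.* Define $\kappa:U/K\to U$ by $\kappa(uK)=u\sigma(u)^{-1}$. It pulls bi-invariant forms back to invariant forms, and its derivative at the base point is $Y\mapsto2Y$. By (5), $\kappa^*x_W$ is a fixed nonzero multiple of $\beta_m(W)$. For a primitive class $x$ we have $\pi^*\kappa^*x=x-\sigma^*x$. Hence
$$\pi^*\beta_m(W)=c\,(x_W-\sigma^*x_W)=c'\,\mathrm{tg}(p_W-p_{W^\sigma}),\qquad c,c'\ne0.\tag{7}$$
With result 2, this proves (i).

A primitive class $x$ in the image of $\pi^*$ has odd degree, so $\sigma^*x=-x$ and $x=\frac12(x-\sigma^*x)$. By results 1 and 2 and formula (7), $x$ is the image of a linear combination of Borel classes. These have degree at least 3, because $\mathfrak g$ is semisimple.

By result 3 and induction on the degree, the Borel classes and the characteristic classes generate the ring $H_c^*(G)$. Both kinds are bounded, by Corollary 5 and result 4. This proves (ii). ∎

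Part (i) gives the following examples.

**(E1)** For the standard representation $W$ of $\mathrm{SL}_d(\mathbb C)$, we have $\beta_{2k-1}(W)\ne0$ when $2\le k\le d$. Here $\mathfrak g_{\mathbb C}=\mathfrak{sl}_d\oplus\mathfrak{sl}_d$, and $p_W-p_{W^\sigma}=\operatorname{tr}Y_1^k\pm\operatorname{tr}Y_2^k$.

**(E2)** For $\mathrm{SL}_d(\mathbb R)$ acting on $W=\mathbb C^d$, and for $\mathrm{SL}_d(\mathbb H)$ acting on $W=\mathbb C^{2d}$, we have $\beta_{2k-1}(W)\ne0$ when $k$ is odd and $3\le k\le\dim W$. Here $W^\sigma\cong W^*$, so $p_W-p_{W^\sigma}=2\operatorname{tr}Y^k$.

**(E3)** Consider $\mathfrak{so}(a,b)$ with $a,b$ odd and $a+b=2k\ge4$. The involution $\sigma$ is conjugation by an orthogonal matrix of determinant $-1$, so it exchanges the half-spin representations $\Delta^\pm$.

The difference of their characters is $\prod_{i=1}^k(e^{y_i/2}-e^{-y_i/2})$. Thus $p_{\Delta^+}-p_{\Delta^-}=k!\,y_1\cdots y_k$. All invariants of lower degree are even in each $y_i$. Therefore
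$$\beta_{2k-1}(\Delta^+)=-\beta_{2k-1}(\Delta^-)\ne0 .$$
By (6), the trivial, vector and adjoint representations have zero Borel classes.

## 6. Proof of Theorem 2

Choose coordinates on $W=\mathbb C^n$ in which the nonzero spaces $W_x$ are coordinate blocks. Put $H_g=\rho(g)\rho(g)^*$ and
$$Q(g_0,\dots,g_{m+1})=Q_n(H_{g_0},\dots,H_{g_{m+1}}).$$
By Proposition 6, $\delta Q$ defines a class in $H^{m+2}_{cb}(G)$. Its image in $H_c^{m+2}(G)$ is zero. We show that the bounded class is nonzero.

**The cycles.** The group $S$ has a cocompact lattice $\Gamma$ [Bo]. Restriction $H_c^*(S)\to H^*(\Gamma)$ is injective, by transfer. By (1), there is a finite chain $z\in\mathbb R[\Gamma^{m+1}]$ that is a cycle in the $\Gamma$-coinvariants and satisfies
$$\mu:=\sum_x x\,\langle\beta_m(W_x),z\rangle\ne0 .$$

Put $a_t=\exp(tX)$, and define the prism operator
$$\Pi_t(g_0,\dots,g_r)=\sum_{j=0}^r(-1)^j(g_0,\dots,g_j,a_tg_j,\dots,a_tg_r).$$
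It satisfies $\partial\Pi_t+\Pi_t\partial=a_t-\mathrm{id}$. It is $\Gamma$-equivariant, because $a_t$ commutes with $\Gamma$. So $z_t=\Pi_tz$ satisfies
$$\partial z_t=a_tz-z\ \text{ in the }\Gamma\text{-coinvariants},\qquad \|z_t\|_1\le(m+1)\|z\|_1 .\tag{8}$$
In particular, $z_t$ is a cycle in the $G$-coinvariants.

**The value of $Q$.** Every vertex of $z_t$ gives a block-diagonal matrix, so Proposition 7 applies. For $g\in\Gamma$, the block of $H_{a_tg}$ on $W_x$ is $e^{2tx}$ times the corresponding block of $H_g$. Thus each simplex of $z_t$ has two proportional vertices in each block, and all the terms $Q_{n_b}$ vanish. By the norm bound in (8),
$$Q(z_t)=\delta T(z_t)+O(1),$$
uniformly in $t$.

The semisimple group $S$ acts with determinant 1 on each block. So $\xi$ and $T$ are $S$-invariant. Since $G$ is semisimple, $\det\rho(a_t)=1$. Indexing the blocks by $x$, we get
$$a_t^*\xi=\xi+2t\sum_x x\,\omega_x .$$
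By (8), $\delta T(z_t)=T(a_tz)-T(z)=2t\mu$. Therefore
$$Q(z_t)=2t\mu+O(1).\tag{9}$$

**Conclusion.** Suppose that $\delta Q=\delta b$ for a bounded continuous invariant cochain $b$. Then $Q-b$ is a continuous cocycle. By Proposition 8(ii), $Q-b=b'+\delta h$, with $b'$ bounded and $h$ invariant. Since $z_t$ is a cycle in the $G$-coinvariants,
$$|Q(z_t)|=|(b+b')(z_t)|\le(m+1)\,\|b+b'\|_\infty\,\|z\|_1$$
for all $t$. This contradicts (9). So $[\delta Q]\neq0$ in degree $m+2=2k+1$. ∎

**The basic example.** Take $G=\mathrm{SL}_3(\mathbb C)$, $S=\mathrm{SL}_2(\mathbb C)$, $X=\operatorname{diag}(1,1,-2)$ and $k=2$. Let $z$ be a fundamental cycle of a closed oriented hyperbolic 3-manifold. Then $\mu$ is a nonzero multiple of its volume. Proposition 8 is not needed here, because $H_c^4(G)=H^4(\mathrm{SU}(3))=0$.

## 7. Proof of Theorem 1

We verify (1) in each case. The resulting kernel is in degree $2k+1$.

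**Special linear groups.** Let $G=\mathrm{SL}_n(\mathbb F)$, with $\mathbb F=\mathbb R,\mathbb C$ or $\mathbb H$, act on its standard complex representation. Take $S=\mathrm{SL}_{n-1}(\mathbb F)$ and $X=\operatorname{diag}(1,\dots,1,1-n)$. The sum in (1) is $\beta_{2k-1}(W_1)$. By (E1) and (E2), it is nonzero in the following ranges.

| $G$ | values of $k$ |
|---|---|
| $\mathrm{SL}_n(\mathbb C)$, $n\ge3$ | $2\le k\le n-1$ |
| $\mathrm{SL}_n(\mathbb R)$, $n\ge4$ | odd, $3\le k\le n-1$ |
| $\mathrm{SL}_n(\mathbb H)$, $n\ge3$ | odd, $3\le k\le 2n-2$ |

**Isometry groups of forms.** For the groups in the next table, choose two dual totally isotropic subspaces of dimension $d$ over the relevant division algebra $\mathbb F$. Let $X$ act on them by $+1$ and $-1$, and by $0$ on the orthogonal complement of their sum. Let $S=\mathrm{SL}_d(\mathbb F)$ act on this pair of subspaces.

The standard complex representation carries an invariant nondegenerate Hermitian form, which identifies $W_{-1}$ with $\overline{W_1}^{\,*}$. By (6), the sum in (1) is $2\beta_{2k-1}(W_1)$. By (E1) and (E2), it is nonzero in the following ranges.

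| $G$ | $\mathbb F$ | values of $k$ |
|---|---|---|
| $\mathrm{SU}(p,d)$, $p\ge d\ge2$ | $\mathbb C$ | $2\le k\le d$ |
| $\mathrm{SO}_0(p,d)$, $p\ge d\ge3$ | $\mathbb R$ | odd, $3\le k\le d$ |
| $\mathrm{Sp}_{2d}(\mathbb R)$, $d\ge3$ | $\mathbb R$ | odd, $3\le k\le d$ |
| $\mathrm{Sp}(p,d)$, $p\ge d\ge2$ | $\mathbb H$ | odd, $3\le k\le 2d$ |
| $\mathrm{SO}^*(2n)$, $d=\lfloor n/2\rfloor\ge2$ | $\mathbb H$ | odd, $3\le k\le 2d$ |

**Spin groups.** Let $\mathfrak g=\mathfrak{so}(p,q)$, with $p,q$ positive and even and $p+q=2k+2\ge6$. Let $S$ have Lie algebra $\mathfrak{so}(p-1,q-1)$, and let $X$ be the standard generator of the commuting $\mathfrak{so}(1,1)$.

In a half-spin representation of $\mathfrak g$, the element $X$ has eigenvalues $\pm\frac12$. Its two eigenspaces are the two half-spin representations of $S$. By (E3), the sum in (1) is $\pm\beta_{2k-1}(\Delta^+)\ne0$. This covers $\mathfrak{so}(2,q)$ for even $q\ge4$.

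For the same $S$ and $X$, the trivial, vector and adjoint representations of $\mathfrak{so}(p,q)$ contribute zero to (1), again by (E3).

**Type $E$.** We use the following standard subalgebras [Be] and branching rules [Sl].

| $\mathfrak g$ | subalgebra, respectively | restriction | $k$ |
|---|---|---|---|
| $\mathfrak e_{6(2)},\ \mathfrak e_{6(-14)}$ | $\mathfrak{so}(6,4),\ \mathfrak{so}(8,2)$ | $27=1+10+16$ | 4 |
| $\mathfrak e_{7(7)},\ \mathfrak e_{7(-5)},\ \mathfrak e_{7(-25)}$ | $\mathfrak{so}(6,6),\ \mathfrak{so}(8,4),\ \mathfrak{so}(10,2)$ | $56=12+12+32$ | 5 |
| $\mathfrak e_{8(8)},\ \mathfrak e_{8(-24)}$ | $\mathfrak{so}(8,8),\ \mathfrak{so}(12,4)$ | $248=120+128$ | 7 |

Each restriction contains exactly one half-spin representation. The other summands are trivial, vector or adjoint. So the choice of $S$ and $X$ made for spin groups satisfies (1).

The algebras $\mathfrak e_{6(6)}$ and $\mathfrak e_{6(-26)}$ contain $\mathfrak{so}(5,5)\oplus\mathbb RX$ and $\mathfrak{so}(9,1)\oplus\mathbb RX$, respectively. Here $27=1+10+16$, and $X$ acts on the summands by $4,-2,1$. By (E3), condition (1) holds with $k=5$.

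**Complex groups.** If a real form satisfies (1), so does its complexification, with the same $S$ and $X$ and the holomorphic extension of $\rho$. This covers $\mathfrak{so}_n(\mathbb C)$ for $n\ge6$, $\mathfrak{sp}_{2d}(\mathbb C)$ for $d\ge3$, and the complex algebras of type $E$.

By the classification of real simple Lie algebras, and since $\mathfrak{sp}_4(\mathbb R)\cong\mathfrak{so}(2,3)$ and $\mathfrak{sp}_4(\mathbb C)\cong\mathfrak{so}_5(\mathbb C)$, the only remaining algebras of real rank at least 2 are those excluded in the statement. ∎
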